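\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[square]{natbib}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}

\title{Strict monotonicity of the critical density of activated random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Activated random walk on $\Z^d$ with sleep rate $\lambda$ fixates below a critical density $\rho_c(\lambda)$ and stays active above it. \citet{Taggi} proved that $\rho_c$ is continuous and posed the problem of showing that it is strictly increasing. We solve this problem in every dimension, with a lower bound on the increments of $\rho_c$ that is linear up to a logarithmic factor.

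The proof compares the effect of adding a particle with the effect of waking one, by means of a random walk stopped at the vacant sites of the stationary configuration in a box. To pass to infinite volume, we show that the stationary density converges to $\rho_c$ faster than every power of the logarithm of the side length.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}\label{sec:intro}

This paper concerns \textbf{activated random walk}, a conservative particle system on $\Z^d$. Each particle is either active or asleep. An active particle performs a rate-one simple random walk. When it is alone at its site, it falls asleep at rate $\lambda\in(0,\infty)$, the \textbf{sleep rate}. A sleeping particle stays in place until another particle arrives and wakes it. The system \textbf{fixates} if every site is visited only finitely many times.

\citet{RSZ} proved that there is a \textbf{critical density} $\rho_c(\lambda)$ with the following property. For every translation-ergodic initial law of active particles with density $\rho$, the system fixates almost surely if $\rho<\rho_c(\lambda)$, and almost surely does not fixate if $\rho>\rho_c(\lambda)$. The function $\rho_c$ is nondecreasing \citep{RS}, and
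\begin{equation}\label{eq:less-than-one}
    \rho_c(\lambda)<1\qquad\text{for all }d\geq1\text{ and }\lambda\in(0,\infty)\,.
\end{equation}
This inequality is due to \citet{HRR} for $d=1$, to \citet{TaggiActive} for $d\geq3$, and to \citet{AFG} for $d=2$. Here we show that every increase of the sleep rate raises the critical density.

\subsection{Main results}\label{ssec:results}

\citet[Theorem~1.1]{Taggi} proved that $\rho_c$ is continuous, with slope at most $1/(\lambda(1+\lambda))$. Strict monotonicity is Open Problem~1 of that paper. Our main theorem solves it on $\Z^d$.

\begin{theorem}[Strict monotonicity]\label{thm:main}
For every $d\geq1$, the function $\lambda\mapsto\rho_c(\lambda)$ is strictly increasing on $(0,\infty)$. More precisely, there is $C=C(d)<\infty$ such that the following holds. For every $\Lambda<\infty$ there is $c=c(d,\Lambda)>0$ with
\[
    \rho_c(\lambda')-\rho_c(\lambda)\geq
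    c\,(\lambda'-\lambda)\Bigl(\log\Bigl(2+\frac1{\lambda'-\lambda}\Bigr)\Bigr)^{-C}
    \qquad\text{for all }0<\lambda<\lambda'\leq\Lambda\,.
\]
\end{theorem}

We deduce this from two estimates in finite volume. Put $p\coloneqq\lambda/(1+\lambda)$. Place one active particle at each site of a finite set $B$, delete particles when they leave $B$, and wait until the remaining ones are asleep. The law $\pi_B$ of the final configuration $\xi\in\{0,1\}^B$ is the \textbf{stationary measure} of $B$. For $Q_L\coloneqq[-L,L]^d\cap\Z^d$ and $\xi\sim\pi_{Q_L}$, the \textbf{stationary density} is
\[
    m_L(p)\coloneqq\frac1{|Q_L|}\,\E\sum_{x\in Q_L}\xi(x)\,.
\]
It is computed from the absorption probabilities of a finite Markov chain, so it is a rational function of $p$.

\begin{theorem}[Approximation of the critical density]\label{thm:rate}
There is $L_0=L_0(d)$ such that, for every $\lambda\in(0,\infty)$ and every $L\geq L_0$,
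\[
    |m_L(p)-\rho_c(\lambda)|\leq\exp\{-(\log L)^{1/5}\}\,.
\]
\end{theorem}

\begin{theorem}[Slope of the stationary density]\label{thm:slope}
There is $C=C(d)$ such that, for every $\Lambda<\infty$, every $\lambda\leq\Lambda$, and every $L\geq L_1(d,\Lambda)$,
\[
    m_L'(p)\geq(\log L)^{-C}\,.
\]
\end{theorem}

Theorem~\ref{thm:rate} is the combination of Propositions~\ref{prop:limit} and~\ref{prop:identify}. Theorem~\ref{thm:slope} is proved in Section~\ref{sec:slope}.

\subsection{Overview of the proofs}\label{ssec:overview}

The slope in Theorem~\ref{thm:slope} tends to zero with $L$, but the error in Theorem~\ref{thm:rate} tends to zero faster. This is enough.

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorems~\ref{thm:rate} and~\ref{thm:slope}]
Let $p'\coloneqq\lambda'/(1+\lambda')$ and $\delta\coloneqq p'-p$, so that $(1+\Lambda)^{-2}(\lambda'-\lambda)\leq\delta\leq\lambda'-\lambda$. For $L\geq\max\{L_0,L_1\}$,
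\[
    \rho_c(\lambda')-\rho_c(\lambda)\geq\delta(\log L)^{-C}-2\exp\{-(\log L)^{1/5}\}\,.
\]
Take $L\coloneqq\lceil\exp\{(C_1\log(2/\delta))^5\}\rceil$. The subtracted term is then at most $2(\delta/2)^{C_1}$. If $C_1=C_1(d,\Lambda)$ is large, this is at most half of the first term.
\end{proof}

\noindent\underline{\textbf{The slope.}}
Let $\alpha_x$ be the expected number of particles that leave the box when one particle is added at $x$ to a stable configuration. Under the stationary measure, $\alpha_x$ has mean one. The derivative $m_L'$ measures a different loss, the one caused by forcing a sleeping particle to jump. We show that this second loss controls the Laplacian of $x\mapsto\alpha_x$ at occupied sites and the value of $\alpha_x$ at vacant sites. The two losses can therefore be compared, at the cost of the time that a random walk needs to find a vacant site.

\smallskip
\noindent\underline{\textbf{The approximation.}}
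Suppose that the local densities at some scale lie in $[a,b]$. The upper bound $b$ allows us to write the odometer as a smooth function plus a nonnegative remainder. The smooth function has few degrees of freedom, so we can take a union bound over it. Once it is fixed, it supplies boundary conditions for many disjoint cubes, and their configurations are independent and stationary. If the median density of such a cube is below $(a+b)/2$, comparison with these cubes lowers $b$ at a larger scale. Otherwise the same argument raises $a$. Iteration gives a limiting density together with a rate.

\smallskip
\noindent\underline{\textbf{Vacant sites.}}
By \eqref{eq:less-than-one}, the limiting density is below one. It follows that a cube of radius $r$ is very unlikely to be full, provided that the odometer in it is not much larger than $r^2$. Section~\ref{sec:vacant} removes this proviso by subtracting, scale after scale, a part of the odometer that does not change the configuration. This yields a vacant site within polylogarithmic distance of every point in the bulk.

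\subsection{Open questions}

The logarithm in Theorem~\ref{thm:main} comes from using the largest distance to a vacant site rather than a typical one.

\begin{problem}
Show that the inverse of $\rho_c$ is locally Lipschitz.
\end{problem}

We do not address the differentiability of $\rho_c$, which is Open Problem~2 of \citet{Taggi}. Taggi works on general unimodular graphs, whereas our proof uses the geometry of $\Z^d$.

\subsection{Related work}

\subsubsection{The critical curve}
\citet{ST} proved that $\rho_c(\lambda)\geq\lambda/(1+\lambda)$. Together with \eqref{eq:less-than-one}, this gives $\rho_c(\lambda)<\rho_c(\lambda')$ when $\lambda'$ is sufficiently large in terms of $\lambda$, but it does not exclude flat pieces. The closest work to ours is \citet{Taggi}, which adapts the enhancement method of \citet{AG} to bound the influence of sleep instructions by that of particles, and proposes the reverse inequality as a route to strict monotonicity. Section~\ref{sec:slope} proves a reverse inequality for one observable, with a polylogarithmic loss. A stopped-walk formula for the effect of added mass appears, for the divisible sandpile, in \citet[Lemma~2.3]{BP}.

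\subsubsection{The stationary measure}
The description of $\pi_B$ used here is due to \citet{LL}. That $m_L$ converges to $\rho_c$ is a form of the density conjecture; see \citet{LS}. In dimension one it was proved by \citet{HJJ}, and again by \citet{Forien}. We need a rate in every dimension, and so we give a complete proof. \citet{JJM} obtained regularity of the one-dimensional stationary measure down to logarithmic scales, using a union bound over the numbers of particles that enter an interval. Our union bound runs over smooth approximations of the boundary values.

\subsubsection{Homogenization}
The scheme of Section~\ref{sec:density}, in which a comparison principle and independence improve one of two bounds at each scale, is familiar from the homogenization of fully nonlinear elliptic equations \citep{CS,AS}. We use no results from that theory.

\subsection{Notation and conventions}

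\begin{itemize}
\item We write $\N\coloneqq\{0,1,\ldots\}$ and $Q_r(x)\coloneqq x+([-r,r]^d\cap\Z^d)$. For $B\subset\Z^d$, the outer vertex boundary is $\partial B$, and $\overline B\coloneqq B\cup\partial B$.
\item $X$ is discrete-time simple random walk, with law $\mathbf P_x$ and transition operator $P$. The lazy operator is $A\coloneqq(I+P)/2$. The exit time from $B$ is $\tau_B$, and
\[
    G_Bf(x)\coloneqq\sum_yG_B(x,y)f(y)\coloneqq\mathbf E_x\sum_{i<\tau_B}f(X_i)\,,
    \qquad T_\ell\coloneqq\mathbf E_0\tau_{Q_\ell}\,.
\]
\item $\langle\cdot,\cdot\rangle$ is the inner product of $\ell^2(\Z^d)$, and $\mathcal E(g)\coloneqq\langle g,(I-P)g\rangle$.
\item Unless we say otherwise, the constants $c$ and $C$, the symbols $O$ and $o$, and the meaning of ``large'' depend only on $d$. In particular, they do not depend on $p$.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

We set up the site-wise construction of the model, allowing boundary conditions for the odometer.

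\subsection{Odometers}

Attach to each site $x$ the \textbf{jumps} $e(x,j)$, $j\geq1$, which are uniform neighbors of $x$, and the \textbf{marks} $\sigma(x,j)$, $j\geq0$, which are Bernoulli$(p)$. All these instructions are independent. In the usual stack construction, $\sigma(x,j)$ records whether a sleep instruction lies between the $j$th and $(j+1)$st jumps at $x$.

Let $B$ be finite and let $\eta\in\N^B$. If every $y\in\overline B$ performs its first $k(y)$ jumps, then the number of particles at $x\in B$ becomes
\[
    n_k(x)\coloneqq\eta(x)-k(x)+\sum_{y\sim x}\#\{j\leq k(y):e(y,j)=x\}\,.
\]
We call $n_k$ the \textbf{configuration} of $k$. A \textbf{capacity} is an array $\kappa(x,j)\in\{0,1\}$ that is independent of the jumps. A function $k:\overline B\to\N$ is a \textbf{supersolution} if $n_k(x)\leq\kappa(x,k(x))$ for all $x\in B$.

Given $\varphi:\partial B\to\N$, start from $k=\varphi$ on $\partial B$ and $k=0$ in $B$. Repeatedly raise $k$ by one at any site of $B$ where the inequality fails. This procedure stays below every supersolution $k'$ with boundary values $\varphi$, because $k\leq k'$ and $k(x)=k'(x)$ imply $n_k(x)\leq n_{k'}(x)$. A supersolution exists almost surely, since all particles can be walked out of $B$. Hence the procedure ends at the least supersolution, whatever the order. We denote it by $U_B^{\eta,\kappa}[\varphi]$. Its configuration takes values in $\{0,1\}$. We omit $\kappa$ when $\kappa=\sigma$, and we also omit $\eta$ when in addition $\eta\equiv1$.

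Two special cases can be read off from the procedure. If $\kappa\equiv1$, then the final configuration equals one at every site where $\eta\geq1$ or $U_B^{\eta,1}[\varphi]>0$. If $\eta\equiv1$ and $\kappa(x,j)=\eta'(x)$ for all $j$, then the final configuration is $\eta'$.

The function $U_B^\eta[0]$ counts the jumps made from each site when $\eta$ is stabilized in $B$. Thus the configuration of $U_B[0]$ has law $\pi_B$. For an i.i.d.\ initial configuration $\eta$ of finite mean, the criterion of \citet{RS} states that
\begin{equation}\label{eq:criterion}
    \P(\text{fixation})=\P\Bigl(\lim_{L\to\infty}U_{Q_L}^\eta[0](0)<\infty\Bigr)\in\{0,1\}\,,
\end{equation}
where the sequence is nondecreasing in $L$.

\begin{lemma}[Comparison]\label{lem:comparison}
\begin{enumerate}[label=\textup{(\alph*)}]
\item $U_B^{\eta,\kappa}[\varphi]$ is nondecreasing in $\varphi$ and nonincreasing in $\kappa$.
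\item If $u=U_V^\eta[\varphi]$ and $B\subseteq V$, then $u=U_B^\eta[u|_{\partial B}]$ on $\overline B$.
\item If $\eta\in\N^{\Z^d}$ and $u=U_V^\eta[0]$ is extended by zero, then $u\leq U_B^\eta[u|_{\partial B}]$ on $\overline B$ for every finite $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
A supersolution remains one when its boundary values are lowered or the capacity is raised. This proves (a). For (b) and (c), replace $u$ in $B$ by its minimum with $U_B^\eta[u|_{\partial B}]$. At each site the new function agrees with one of the two functions, and it is no larger than that function at the neighbors. It is therefore a supersolution in $V$ with the same boundary values, so it is at least $u$. The reverse inequality in (b) holds because $u$ is a supersolution in $B$.
\end{proof}

\subsection{Stopping points and the stationary measure}

Let $u:S\to\N$ be a random function on a finite set $S$. We allow $u$ to be undefined on part of the probability space, and every event concerning $u$ includes the requirement that it is defined. We call $u$ a \textbf{stopping point} if there is a $\sigma$-field $\mathcal F_0$, independent of the jumps on $S$, such that for every $k:S\to\N$ the event $\{u=k\}$ is determined by $\mathcal F_0$ and the jumps $e(x,j)$ with $j\leq k(x)$.

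For deterministic $\eta$ and $\varphi$, the function $U_B^{\eta,\kappa}[\varphi]$ is a stopping point, with $\mathcal F_0$ generated by $\kappa$. The restriction of a stopping point to a subset is a stopping point, as one sees by adding the jumps at the other sites to $\mathcal F_0$.

The instructions \textbf{shifted} by $h$ are $e(x,h(x)+j)$ and $\sigma(x,h(x)+j)$. Suppose that $h=U_B^{\eta,\kappa}[\varphi]$ with $\eta$, $\kappa$, and $\varphi$ deterministic. Then $h$ is determined by the jumps that it uses. The shifted instructions therefore have the original law, and they are independent of $h$ and of those jumps. Moreover, for the capacity $\sigma$ and every $k\geq0$,
\begin{equation}\label{eq:shift}
\begin{gathered}
    h+k\text{ is a supersolution for }\eta\text{ if and only if}\\
    k\text{ is a supersolution for }n_h\text{ with the shifted instructions,}
\end{gathered}
\end{equation}
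and the two functions have the same configuration.

\begin{lemma}[\citealp{LL}]\label{lem:stationary}
Let $\eta\geq1$ and $\varphi$ be deterministic. Then the configuration of $U_B^\eta[\varphi]$ has law $\pi_B$. Moreover, adding an active particle at a fixed site to a sample of $\pi_B$ and stabilizing gives a sample of $\pi_B$.
\end{lemma}

\begin{proof}
Let $h\coloneqq U_B^{\eta,1}[\varphi]$. Then $n_h\equiv1$ and $h\leq U_B^\eta[\varphi]$. By \eqref{eq:shift}, the difference is $U_B[0]$ for the shifted instructions, which proves the first claim.

For the second, take $\eta=1+\one_{\{x\}}$ and $\varphi=0$, and begin the procedure by stabilizing the all-one configuration. A mark needs to be read only when its site holds exactly one particle. So at that moment the unused jumps, the later marks, and the current marks of the vacant sites are unread. The rest of the procedure is therefore a fresh stabilization with one added particle.
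\end{proof}

\section{Basic estimates}\label{sec:estimates}

This section shows that an odometer solves a Poisson equation up to a small error, and it counts smooth functions.

\subsection{Random walk estimates}

We use the following standard facts; see \citet[Chapters~2 and~6]{LawlerLimic}. Let $B$ be a cube of radius at most $r$, with $r\geq1$. The expected time spent in any coordinate hyperplane before $\tau_B$ is at most $Cr$. In particular,
\begin{equation}\label{eq:green}
    G_B(x,y)\leq Cr\,,\qquad \mathbf E_x\tau_B\leq Cr^2\,.
\end{equation}
Also $\ell^2\leq T_\ell\leq C\ell^2$. For $k\geq1$ we have $A^k(x,x)\leq Ck^{-1/2}$ and
\begin{equation}\label{eq:heat}
    \sum_z|A^k(x,z)-A^k(y,z)|\leq\frac{C|x-y|}{\sqrt k}\,,\qquad
    \sum_{z:|z-x|\geq s}A^k(x,z)\leq Ce^{-cs^2/k}\,.
\end{equation}
Splitting $A^k$ into three factors shows that all third differences of $A^kf$ satisfy
\begin{equation}\label{eq:third}
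    \|\nabla^3A^kf\|_\infty\leq Ck^{-3/2}\|f\|_\infty\,.
\end{equation}
Finally, $I-A^k=\frac12(I-P)\sum_{i<k}A^i$ and $G_B(I-P)f(x)=f(x)-\mathbf E_xf(X_{\tau_B})$. Hence
\begin{equation}\label{eq:smoothing}
    |G_B\xi-G_BA^k\xi|\leq k\qquad\text{for every }\xi:\Z^d\to[0,1]\,.
\end{equation}

\subsection{The Poisson equation}

Extend $u:\overline B\to\N$ by zero and put
\[
    \nu_u(x)\coloneqq\sum_y\sum_{j\leq u(y)}\bigl(\one_{\{e(y,j)=x\}}-P(y,x)\bigr)\,,\qquad x\in\Z^d\,.
\]
The definition of $n_u$ can then be written as
\begin{equation}\label{eq:poisson}
    (I-P)u=\eta-n_u+\nu_u\qquad\text{in }B\,.
\end{equation}

\begin{lemma}\label{lem:noise}
Let $u$ be a stopping point and let $g$ be deterministic and finitely supported. For all $H,s>0$,
\[
    \P\bigl(u\leq H,\ |\langle g,\nu_u\rangle|\geq s\bigr)\leq2\exp\Bigl\{-\frac{s^2}{8dH\mathcal E(g)}\Bigr\}\,.
\]
\end{lemma}

\begin{proof}
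For deterministic $k$, the variable $\langle g,\nu_k\rangle$ is the sum of the independent centered terms $g(e(y,j))-Pg(y)$ over $j\leq k(y)$. Let $\bar k\equiv\lfloor H\rfloor$ on the domain of $u$. For $k\leq\bar k$ and $\theta\in\R$, Jensen's inequality in the unused jumps gives
\[
    \E\bigl[e^{\theta\langle g,\nu_k\rangle};u=k\bigr]\leq\E\bigl[e^{\theta\langle g,\nu_{\bar k}\rangle};u=k\bigr]\,.
\]
Sum over $k$. Since $\sum_y\max_{z\sim y}|g(z)-g(y)|^2\leq4d\mathcal E(g)$, Hoeffding's lemma bounds the sum by $\exp\{2d\theta^2H\mathcal E(g)\}$. Chernoff's bound completes the proof.
\end{proof}

\begin{lemma}[Green formula]\label{lem:green}
Let $r$ be large, let $B$ be a cube of radius at most $r$, and let $\eta\in\{0,1\}^B$. Let $u$ be a stopping point on $\overline B$ with $n_u\in\{0,1\}^B$ and $u\leq2r^{2.01}$ on $\partial B$. Outside an event of probability at most $\exp\{-r^{1/6}\}$,
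\[
    \bigl|u(x)-\mathbf E_xu(X_{\tau_B})-G_B(\eta-n_u)(x)\bigr|\leq r^{1.6}\qquad\text{for all }x\in B\,.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:poisson}, the expression inside the absolute value is $\langle g,\nu_u\rangle$ with $g=G_B(x,\cdot)$. Here $\mathcal E(g)=G_B(x,x)\leq Cr$. On $\{u\leq8r^{2.01}\}$, Lemma~\ref{lem:noise} bounds the failure probability by $2|B|\exp\{-cr^{0.19}\}$.

Suppose instead that $H<\max u\leq2H$ for some $H\geq8r^{2.01}$. By \eqref{eq:green}, the expression is at least $H/2$ at a maximizer. This has probability at most $2|B|e^{-cH/r}$, and we sum over $H=2^i\cdot8r^{2.01}$, $i\geq0$.
\end{proof}

In particular, for large $L$,
\begin{equation}\label{eq:apriori}
    \P\bigl(\max U_{Q_L}^\eta[0]>CL^2\bigr)\leq\exp\{-L^{1/6}\}\qquad\text{for every }\eta\in\{0,1\}^{Q_L}\,.
\end{equation}

\subsection{Counting smooth functions}

\begin{lemma}\label{lem:net}
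Let $r\geq2$, let $\Gamma$ be a cube of side $N$, and let $1\leq m\leq N$ and $\gamma\geq m^{-3}$. There is a set $\mathcal N$ of functions on $\Gamma$ with
\[
    \log|\mathcal N|\leq C\log r+C(N/m)^d\log(2N/m)
\]
and the following property. Every $\psi:\Z^d\to\R$ with $|\psi|\leq r^3$ and $\|\nabla^3\psi\|_\infty\leq\gamma$ is within $C\gamma m^3$ of an element of $\mathcal N$, uniformly on $\Gamma$.
\end{lemma}

\begin{proof}
By the discrete Taylor formula, on any cube of side $s$ the function $\psi$ is within $C\gamma s^3$ of a polynomial of degree at most two. These polynomials form a space of bounded dimension. In any norm on such a space, a ball of radius $R$ is covered by $(1+2R/\varepsilon)^C$ balls of radius $\varepsilon$.

Thus $\psi$ is within $C\gamma N^3$, on $\Gamma$, of one of at most $r^C$ polynomials $q$. Cover $\Gamma$ by at most $C(N/m)^d$ subcubes of side $m$. On each of them, $\psi-q$ is within $C\gamma m^3$ of one of at most $(2N/m)^C$ polynomials. Let $\mathcal N$ consist of the resulting piecewise polynomial functions.
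\end{proof}

\section{The stationary density}\label{sec:density}

In this section we prove Theorem~\ref{thm:rate}. Subsection~\ref{ssec:contraction} constructs a limiting density $\rho_*$, and Subsection~\ref{ssec:identify} shows that it equals $\rho_c$.

\subsection{Local solutions}

An \textbf{$r$-solution} is a stopping point $u$ on $\overline{Q_r}$ such that, whenever $u$ is defined,
\[
    u\leq r^{2.01}\qquad\text{and}\qquad u=U_{Q_r}[u|_{\partial Q_r}]\,.
\]
Its boundary values may depend on the instructions in $Q_r$. We write $\xi$ for its configuration, and we extend $u$ and $\xi$ by zero. By Lemma~\ref{lem:comparison}(b), if $Q_r\subseteq V$, then the restriction of $U_V[0]$ is an $r$-solution, defined on the event that this restriction is at most $r^{2.01}$. Throughout, $r$ is a large integer and
\[
    t_*\coloneqq\lceil r^{1.98}\rceil\,.
\]

\begin{lemma}\label{lem:expansion}
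Let $u$ be an $r$-solution. Then $\|\nabla^3A^{t_*}u\|_\infty\leq Cr^{-0.96}$. Outside an event of probability at most $\exp\{-r^{1/6}\}$,
\begin{equation}\label{eq:expansion}
    u=A^{t_*}u+\frac12\sum_{k<t_*}A^k(1-\xi)+O(r^{1.6})\qquad\text{on }Q_{0.9r}\,.
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:third}. Next, $u-A^{t_*}u=\frac12\sum_{k<t_*}A^k(I-P)u$. By \eqref{eq:poisson}, the function $(I-P)u-(1-\xi)-\nu_u$ vanishes on $Q_r$, and it is $O(r^{2.01})$ elsewhere. By \eqref{eq:heat}, it contributes $o(1)$ at every $x\in Q_{0.9r}$.

The contribution of $\nu_u$ at $x$ is $\langle g,\nu_u\rangle$ with $g=\frac12\sum_{k<t_*}A^k(x,\cdot)$. We have $\mathcal E(g)=g(x)-A^{t_*}g(x)\leq Cr$. Apply Lemma~\ref{lem:noise} with $s=r^{1.6}$ and take a union bound over $x$.
\end{proof}

We next compare an $r$-solution with a cube that has deterministic boundary values. For $B=Q_\ell(z)$ and $\varphi:\partial B\to\N$, let $\xi^\varphi$ be the configuration of $U_B[\varphi]$, and define the weighted densities
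\[
    Z(z)\coloneqq\frac{G_B\xi(z)}{T_\ell}\,,\qquad Y^\varphi(z)\coloneqq\frac{G_B\xi^\varphi(z)}{T_\ell}\,.
\]
The variable $Y^\varphi(z)$ depends only on the instructions in $\overline B$. By Lemma~\ref{lem:stationary}, its law depends neither on $\varphi$ nor on $z$. Let $Y_\ell$ denote a variable with this law.

\begin{lemma}\label{lem:block}
Let $u$ be an $r$-solution, let $B=Q_\ell(z)\subseteq Q_r$, and let $\varphi\leq2r^{2.01}$ be deterministic. Outside an event of probability at most $2\exp\{-r^{1/6}\}$,
\begin{align*}
    \varphi\leq u\text{ on }\partial B&\quad\Longrightarrow\quad
    T_\ell\bigl(Z(z)-Y^\varphi(z)\bigr)\leq\mathbf E_z(u-\varphi)(X_{\tau_B})+2r^{1.6}\,,\\
    \varphi\geq u\text{ on }\partial B&\quad\Longrightarrow\quad
    T_\ell\bigl(Y^\varphi(z)-Z(z)\bigr)\leq\mathbf E_z(\varphi-u)(X_{\tau_B})+2r^{1.6}\,.
\end{align*}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:comparison}, $U_B[\varphi](z)\leq u(z)$ in the first case and $U_B[\varphi](z)\geq u(z)$ in the second. Expand both sides by Lemma~\ref{lem:green}.
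\end{proof}

\subsection{Concentration of local densities}\label{ssec:contraction}

We use three slowly growing parameters:
\[
    M\coloneqq\lceil(\log\log r)^2\rceil\,,\qquad K\coloneqq\lceil(\log r)^2\rceil\,,\qquad W\coloneqq\exp\{(\log r)^{1/3}\}\,.
\]

\begin{lemma}[Contraction]\label{lem:contraction}
Let $t\in[r^{1.6},r^{1.7}]$ be an integer, and let $J=[a,b]\subseteq[0,1]$ have length $w\geq1/W$. There are a deterministic integer $t'\in[t,W^{11}t]$ and a deterministic interval $J'\subseteq J$ of length $(1-cM^{-8})w$ such that, for every $r$-solution and every $s\in[r/2,0.9r]$,
\[
    \P\bigl(A^t\xi\in J\text{ on }Q_s,\text{ but }A^{t'}\xi\notin J'\text{ somewhere in }Q_{s-3r^{0.995}}\bigr)\leq e^{-c(\log r)^2}\,.
\]
\end{lemma}

\begin{proof}
Set
\[
    \ell\coloneqq\lceil W\sqrt t\,\rceil\,,\qquad T\coloneqq M^8\ell^2\,,\qquad N\coloneqq K\ell\,,\qquad t'\coloneqq\lceil W^8\ell^2\rceil\,.
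\]
Then $r^{1.6}\leq t=o(w\ell^2)$. Assume first that
\begin{equation}\label{eq:median}
    \P(Y_\ell\leq b-w/2)\geq1/2\,.
\end{equation}
We show that in this case $b$ can be lowered. We work on the event that $A^t\xi\in J$ on $Q_s$ and \eqref{eq:expansion} holds.

\smallskip
\noindent\emph{Step 1.} We split $u$ into a smooth part and a nonnegative remainder. Define $D\coloneqq\min\{w,(b-A^t\xi)_+\}$ on $\Z^d$. It equals $b-A^t\xi$ on $Q_s$. By the tail bound in \eqref{eq:heat}, for $t\leq k\leq t_*$,
\[
    A^k(1-\xi)=1-b+A^{k-t}D+O(r^{-10})\qquad\text{on }Q_{s-r^{0.995}}\,.
\]
Inserting this in \eqref{eq:expansion} gives
\begin{equation}\label{eq:split}
    u=\psi+\omega+O(t)\qquad\text{on }Q_{s-r^{0.995}}\,,
\end{equation}
where
\[
    \psi\coloneqq A^{t_*}u+\frac{(1-b)t_*}2+\frac12\sum_{T\leq k<t_*}A^kD\,,\qquad
    \omega\coloneqq\frac12\sum_{k<T}A^kD\geq0\,.
\]
We have $|\psi|\leq r^3$. By \eqref{eq:third} and Lemma~\ref{lem:expansion},
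\[
    \|\nabla^3\psi\|_\infty\leq Cr^{-0.96}+CwT^{-1/2}\leq\frac{Cw}{M^4\ell}\,.
\]

\smallskip
\noindent\emph{Step 2.} We take a union bound over the smooth part. Fix $y\in Q_{s-2r^{0.995}}$, and apply Lemma~\ref{lem:net} to $Q_{2N}(y)$ with $m=M\ell$. We obtain a deterministic set $\mathcal N$ with precision $Cw\ell^2/M$ and
\begin{equation}\label{eq:entropy}
    \log|\mathcal N|\leq C\log r+C(K/M)^d\log K=o(K^d)\,.
\end{equation}
Let $\varepsilon\coloneqq C(w\ell^2/M+t)=o(w\ell^2)$, with $C$ large. For $f\in\mathcal N$, put $\varphi_f\coloneqq\lfloor f-\varepsilon\rfloor_+$. By \eqref{eq:split} and $\omega\geq0$, some $f\in\mathcal N$ satisfies
\begin{equation}\label{eq:sandwich}
    \varphi_f\leq u\leq\varphi_f+\omega+3\varepsilon\qquad\text{on }Q_{2N}(y)\,.
\end{equation}
We may therefore discard every $f$ with $\max\varphi_f>2r^{2.01}$.

Call $z\in Q_N(y)$ \textbf{light} for $f$ if $Y^{\varphi_f}(z)\leq b-w/2$. For fixed $f$, these events are independent within each residue class of $z$ modulo $2\ell+3$. Each class has at least $cK^d$ points in $Q_N(y)$. By \eqref{eq:median} and Hoeffding's inequality, at least a quarter of the points of $Q_N(y)$ are light for $f$, except with probability at most $C\ell^de^{-cK^d}$.

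By \eqref{eq:entropy}, outside an event of probability at most $e^{-c(\log r)^2}$, this holds for all $y$ and $f$, and the conclusion of Lemma~\ref{lem:block} holds for all the cubes and boundary values involved. We work outside that event.

\smallskip
\noindent\emph{Step 3.} We show that light points force the density below $b$. Put
\[
    \Phi(z)\coloneqq b-Z(z)+T_\ell^{-1}\,\mathbf E_z\,\omega(X_{\tau_{Q_\ell(z)}})\,.
\]
For every $z\in Q_N(y)$, \eqref{eq:smoothing} gives $Z(z)\leq b+t/T_\ell$, so $\Phi(z)\geq-o(w)$. If $z$ is light for the function $f$ in \eqref{eq:sandwich}, then Lemma~\ref{lem:block} gives $\Phi(z)\geq w/2-o(w)$. Hence the average of $\Phi$ over $Q_N(y)$ is at least $w/9$.

This average is a sum of convolutions:
\begin{equation}\label{eq:averaged}
    b-(\mu_1*\xi)(y)+\frac{T}{2T_\ell}(\mu_2*D)(y)\geq\frac w9\qquad\text{for }y\in Q_{s-2r^{0.995}}\,.
\end{equation}
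Here $\mu_1$ and $\mu_2$ are deterministic probability measures whose first absolute moments are at most $C(N+\sqrt T)\leq CK\ell$. By \eqref{eq:heat}, convolving a function $g$ with $|g|\leq1$ by such a measure changes $A^{t'}g$ by at most $CK\ell/\sqrt{t'}\leq W^{-3}$. The kernel of $A^t$ is also such a measure. Together with the tail bound, this gives $A^{t'}D=b-A^{t'}\xi+O(W^{-3})$ on $Q_{s-3r^{0.995}}$. Applying $A^{t'}$ to \eqref{eq:averaged}, we obtain on that cube
\[
    \Bigl(1+\frac T{2T_\ell}\Bigr)\bigl(b-A^{t'}\xi+CW^{-3}\bigr)\geq\frac w{10}\,.
\]
Since $T/T_\ell\leq M^8$ and $W^{-3}=o(M^{-8}w)$, it follows that $A^{t'}\xi\leq b-2cM^{-8}w$ there, for some $c>0$.

It remains to check the lower endpoint. The tail bound gives $A^{t'}\xi\geq a-r^{-10}$. Thus the values of $A^{t'}\xi$ lie in a deterministic subinterval of $[0,1]$ of length at most $(1-cM^{-8})w$, which leaves $J$ by at most $r^{-10}$. We take this interval as $J'$. The inclusion $J'\subseteq J$ is meant up to this error, and only the bound on the length of $J'$ is used below.

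\smallskip
\noindent\emph{Step 4.} If \eqref{eq:median} fails, then $\P(Y_\ell\geq a+w/2)\geq1/2$, and we raise $a$. Take $D\coloneqq\min\{w,(A^t\xi-a)_+\}$. Then \eqref{eq:split} becomes $u=\psi-\omega+O(t)$, where $\psi$ is defined with $a$ in place of $b$ and $-D$ in place of $D$. With $\varphi_f\coloneqq\lceil f+\varepsilon\rceil_+$, some $f$ satisfies $\varphi_f-\omega-3\varepsilon\leq u\leq\varphi_f$; in particular $\varphi_f\leq2r^{2.01}$. Count the points with $Y^{\varphi_f}(z)\geq a+w/2$, replace $b-Z$ by $Z-a$ in $\Phi$, and use the second implication of Lemma~\ref{lem:block}. The same estimates give $A^{t'}\xi\geq a+2cM^{-8}w$.
\end{proof}

\begin{proposition}[The limiting density]\label{prop:limit}
There is $\rho_*=\rho_*(d,p)\in[0,1]$ such that, for large $L$,
\begin{gather}
    |m_L(p)-\rho_*|\leq\exp\{-(\log L)^{1/5}\}\,,\label{eq:mean}\\
    \P\bigl(|Y_L-\rho_*|>\exp\{-(\log L)^{1/5}\}\bigr)\leq e^{-c(\log L)^2}\,.\label{eq:Y}
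\end{gather}
\end{proposition}

\begin{proof}
\emph{Step 1.} Start from $t=\lceil r^{1.6}\rceil$, $J=[0,1]$, and $s=0.9r$. Apply Lemma~\ref{lem:contraction} until the interval is shorter than $1/W$. This takes at most $CM^8\log W$ steps. During these steps $t$ grows by a factor at most $\exp\{CM^8(\log r)^{2/3}\}=r^{o(1)}$ and $s$ stays above $r/2$, so the lemma applies each time.

By the tail bound in \eqref{eq:heat}, we obtain a deterministic interval $J_r$ of length at most $2/W$ such that, for every $r$-solution,
\begin{equation}\label{eq:interval}
    \P\bigl(A^k\xi(0)\notin J_r\text{ for some }r^{1.7}\leq k\leq r^{1.9}\bigr)\leq e^{-c(\log r)^2}\,.
\end{equation}

\smallskip
\noindent\emph{Step 2.} Let $r\leq r'\leq2r$. The restrictions of $U_{Q_{2r}}[0]$ are an $r$-solution and an $r'$-solution. By \eqref{eq:apriori}, both are defined with probability tending to one. For $k=\lceil r^{1.8}\rceil$, their values of $A^k\xi(0)$ differ by at most $r^{-10}$. By \eqref{eq:interval}, the intervals $J_r$ and $J_{r'}$ are therefore at distance at most $r^{-10}$. Summing over dyadic scales, we find $\rho_*$ such that every point of $J_r$ is within $\exp\{-(\log r)^{1/4}\}$ of $\rho_*$.

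\smallskip
\noindent\emph{Step 3.} Let $\xi$ be the configuration of $U_{Q_L}[0]$, extended by zero. Take $r\coloneqq\lfloor L^{0.999}\rfloor$ and $k\coloneqq\lceil r^{1.8}\rceil$. Since $CL^2\leq r^{2.01}$, we can apply \eqref{eq:apriori} and \eqref{eq:interval} around every point of $Q_{L-r}$. With probability at least $1-e^{-c(\log L)^2}$,
\[
    |A^k\xi-\rho_*|\leq2\exp\{-(\log r)^{1/4}\}\qquad\text{on }Q_{L-r}\,.
\]
The functions $\xi$ and $A^k\xi$ have the same sum, and the sites outside $Q_{L-r}$ contribute at most $CrL^{d-1}$ to the latter. This proves \eqref{eq:mean}. The walk spends expected time at most $CrL$ in $Q_L\setminus Q_{L-r}$ before leaving $Q_L$. Together with \eqref{eq:smoothing}, this proves \eqref{eq:Y}.
\end{proof}

\subsection{Identification of the limit}\label{ssec:identify}

\begin{proposition}\label{prop:identify}
For every $\lambda\in(0,\infty)$, we have $\rho_*=\rho_c(\lambda)$.
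\end{proposition}

\begin{proof}
Let $\eta$ be i.i.d.\ Bernoulli$(\rho)$ with $0<\rho<1$, independent of the instructions. By the theorem of \citet{RSZ} and \eqref{eq:less-than-one}, it suffices to show that $\eta$ does not fixate if $\rho>\rho_*$ and fixates if $\rho<\rho_*$. Put $\delta\coloneqq|\rho-\rho_*|/4$. In this proof, constants may depend on $\delta$, and Lemma~\ref{lem:green} is applied conditionally on $\eta$. By \eqref{eq:green} and Hoeffding's inequality,
\begin{equation}\label{eq:eta}
    \P\bigl(|G_{Q_\ell}\eta(0)-\rho T_\ell|>\delta T_\ell\bigr)\leq2e^{-c\ell}\,.
\end{equation}

\smallskip
\noindent\emph{Step 1.} Suppose that $\rho>\rho_*$, and let $V=Q_L$. Let $h\coloneqq U_V^{1,\kappa}[0]$ with $\kappa(x,j)=\eta(x)$, so that $n_h=\eta$. Let $u'$ be $U_V^\eta[0]$ for the instructions shifted by $h$. It has the same law as $U_V^\eta[0]$. By \eqref{eq:shift}, $U_V[0]\leq h+u'$.

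Let $\xi$ be the configuration of $U_V[0]$. By Lemma~\ref{lem:green}, \eqref{eq:Y}, and \eqref{eq:eta}, with probability tending to one,
\[
    u'(0)\geq U_V[0](0)-h(0)\geq G_V(\eta-\xi)(0)-2L^{1.6}\geq\delta L^2\,.
\]
By \eqref{eq:criterion}, the system does not fixate.

\smallskip
\noindent\emph{Step 2.} From now on $\rho<\rho_*$. Fix an integer $C_0$ with $\mathbf E_x\tau_{Q_\ell}\leq C_0\ell^2$ for all $x$ and $\ell\geq1$, and put $H_\ell\coloneqq2C_0\ell^2$. Call a triple $(x,\ell,H)$ \textbf{good} if
\[
    U_{Q_\ell(x)}^\eta[H](x)\leq H-\delta\ell^2\,,
\]
where the boundary values are constant. We claim that, for large $\ell$ and every integer $H\in[H_\ell,\ell^{2.01}]$, the triple is good with probability at least $1-e^{-c(\log\ell)^2}$.

Let $B=Q_\ell(x)$ and $h\coloneqq U_B^{\eta,1}[H]$. Outside the exceptional event of Lemma~\ref{lem:green}, we have $h\geq H-C_0\ell^2-\ell^{1.6}>0$ in $B$, and hence $n_h\equiv1$. By \eqref{eq:shift}, the configuration $\xi$ of $U_B^\eta[H]$ then equals that of $U_B[0]$ for the shifted instructions, which has law $\pi_B$. Outside the exceptional events of \eqref{eq:Y} and \eqref{eq:eta}, we obtain $G_B(\eta-\xi)(x)\leq-2\delta T_\ell$. A second application of Lemma~\ref{lem:green} proves the claim.

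\smallskip
\noindent\emph{Step 3.} Let $u\coloneqq U_{Q_L}^\eta[0]$, extended by zero. By Lemma~\ref{lem:comparison},
\begin{equation}\label{eq:descent}
    (x,\ell,H)\text{ good and }u\leq H\text{ on }\partial Q_\ell(x)\quad\Longrightarrow\quad u(x)\leq H-\delta\ell^2\,.
\end{equation}
First take $\ell=\lfloor L^{0.999}\rfloor$. With probability tending to one, $\max u\leq\ell^{2.01}$, and all triples with $x\in Q_L$ and $H_\ell\leq H\leq\ell^{2.01}$ are good. Then $\max u\leq H_\ell$, since otherwise \eqref{eq:descent} fails at a maximizer with $H=\max u$.

Next choose $\theta\in(0,1/2)$ with $2C_0(1-2\theta)^2\geq2C_0-\delta$. By Step~2, there is $\ell_0\geq1/\theta$ such that, with probability at least $3/4$, every triple $(x,\ell,H_\ell)$ with $\ell\geq\ell_0$ and $x\in Q_{2\ell/\theta}$ is good. On this event, for $\ell\geq\ell_0$ and $\ell'\coloneqq\lfloor(1-\theta)\ell\rfloor$, \eqref{eq:descent} gives
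\[
    u\leq H_\ell\text{ on }Q_{2\ell/\theta}\quad\Longrightarrow\quad u\leq H_{\ell'}\text{ on }Q_{2\ell'/\theta}\,.
\]
Iterating, we find that $\P(u(0)\leq H_{\ell_0})\geq1/2$ for all large $L$. By \eqref{eq:criterion}, the system fixates.
\end{proof}

\section{Vacant sites}\label{sec:vacant}

In this section and the next, $\lambda\leq\Lambda$, and ``large'' may depend on $d$ and $\Lambda$. By Proposition~\ref{prop:identify} and \eqref{eq:less-than-one}, we have $\rho_*\leq\rho_c(\Lambda)<1$.

\begin{proposition}[No large full cubes]\label{prop:vacant}
Let $\xi\sim\pi_{Q_L}$ and $R\coloneqq(\log L)^{300}$. For large $L$, with probability at least $1-L^{-3d}$, every cube $Q_R(x)$ with $x\in Q_{L/2}$ contains a vacant site.
\end{proposition}

\begin{proof}
Let $q(r)$ be the supremum of $\P(\xi\equiv1\text{ on }Q_{\min\{r,R\}})$ over all $r$-solutions, on all probability spaces. We bound $q(r)$ directly for $r\leq R$ and by a recursion for $r>R$.

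\smallskip
\noindent\emph{Step 1.} We show that $q(r)\leq\exp\{-r^{0.005}\}$ for large $r\leq R$. Put $\ell\coloneqq\lfloor r^{0.85}\rfloor$ and $N\coloneqq\lfloor r^{0.86}\rfloor$. Suppose that $\xi\equiv1$ on $Q_r$. Then \eqref{eq:expansion} and \eqref{eq:heat} give $u=A^{t_*}u+O(r^{1.6})$ on $Q_{2N}$.

Apply Lemma~\ref{lem:net} to $Q_{2N}$, with $m$ equal to its side and $\gamma=Cr^{-0.96}$. After lowering and rounding the elements of $\mathcal N$, we obtain at most $r^C$ deterministic functions $\varphi$, with values in $\N\cap[0,r^{2.01}]$, one of which satisfies $\varphi\leq u\leq\varphi+Cr^{1.62}$ on $Q_{2N}$. For this $\varphi$, Lemma~\ref{lem:block} gives
\[
    Y^\varphi(z)\geq1-Cr^{-0.08}\qquad\text{for all }z\in Q_N\,.
\]
For fixed $\varphi$, at least $cr^{0.01}$ of these variables are independent. By \eqref{eq:Y}, each is at most $(1+\rho_c(\Lambda))/2$ with probability at least $1/2$. Adding the exceptional events of Lemmas~\ref{lem:expansion} and~\ref{lem:block}, we get
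\[
    q(r)\leq r^C2^{-cr^{0.01}}+r^C\exp\{-r^{1/6}\}\leq\exp\{-r^{0.005}\}\,.
\]

\smallskip
\noindent\emph{Step 2.} We show that, for large $r$ and $\ell\coloneqq\lfloor r^{0.9}\rfloor$,
\begin{equation}\label{eq:recursion}
    q(r)\leq r^Cq(\ell)+\exp\{-r^{0.005}\}\,.
\end{equation}
The terms with $k<\ell^2$ contribute at most $\ell^2$ to \eqref{eq:expansion}. By \eqref{eq:third}, the sum of $A^{t_*}u$ and the terms with $k\geq\ell^2$ has third differences at most $C/\ell$. By Lemma~\ref{lem:net}, there are at most $r^C$ deterministic functions $\varphi$, with values in $\N\cap[0,r^{2.01}]$, one of which satisfies $\varphi\leq u\leq\varphi+C\ell^2$ on $\partial Q_\ell$.

For each $\varphi$, let $h_\varphi\coloneqq U_{Q_\ell}^{1,1}[\varphi]$. Its configuration is identically one. For the function $\varphi$ just chosen, Lemma~\ref{lem:comparison} gives $h_\varphi\leq u$. Lemma~\ref{lem:green}, applied to $u$ and to $h_\varphi$ in $Q_\ell$, gives $u-h_\varphi\leq C\ell^2+2r^{1.6}$. Thus, outside an event of probability at most $r^C\exp\{-r^{1/6}\}$, some $\varphi$ satisfies
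\begin{equation}\label{eq:window}
    0\leq u-h_\varphi\leq\ell^{2.01}\qquad\text{on }\overline{Q_\ell}\,.
\end{equation}

Now fix $\varphi$, and regard $u-h_\varphi$ as defined on the event \eqref{eq:window}. It is a stopping point for the instructions shifted by $h_\varphi$. To see this, add to $\mathcal F_0$ the function $h_\varphi$, the jumps that it uses, and the jumps on $\overline{Q_r}\setminus\overline{Q_\ell}$; the shifted jumps on $\overline{Q_\ell}$ are independent of the enlarged $\sigma$-field. By \eqref{eq:shift} and Lemma~\ref{lem:comparison}(b), $u-h_\varphi$ is therefore an $\ell$-solution, and its configuration is the restriction of $\xi$. A union bound over $\varphi$ proves \eqref{eq:recursion}.

\smallskip
\noindent\emph{Step 3.} Let $r_0\coloneqq\lfloor L/3\rfloor$ and $r_{i+1}\coloneqq\lfloor r_i^{0.9}\rfloor$, and stop at the first $r_i\leq R$. All these radii are at least $R^{0.9}/2$, and their product is at most $L^{10}$. Steps~1 and~2 give
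\[
    q(r_0)\leq L^C\exp\{-R^{0.004}\}=L^C\exp\{-(\log L)^{1.2}\}\,.
\]
Around every $x\in Q_{L/2}$, the restriction of $U_{Q_L}[0]$ is an $r_0$-solution. All of them are defined outside the event in \eqref{eq:apriori}. A union bound over $x$ completes the proof.
\end{proof}

\section{The slope of the stationary density}\label{sec:slope}

Let $V=Q_L$, and regard $\xi\in\{0,1\}^V$ as a configuration of sleeping particles. We consider two ways of disturbing it, each followed by stabilization with fresh instructions.

Let $\alpha_x(\xi)$ be the expected number of particles that leave $V$ when an active particle is added at $x$. We set $\alpha_x\coloneqq1$ for $x\notin V$. Let $\beta_y(\xi)$ be the expected number that leave when the sleeping particle at $y$ is \textbf{kicked}, meaning that its current mark is changed to zero, so that it must jump. We set $\beta_y(\xi)\coloneqq0$ if $\xi(y)=0$.

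From now on, $\xi\sim\pi_V$. We have $0\leq\alpha_x\leq|V|+1$. By Lemma~\ref{lem:stationary} and conservation of particles,
\begin{equation}\label{eq:mean-one}
    \E\alpha_x=1\qquad\text{for every }x\,.
\end{equation}

\begin{lemma}\label{lem:russo}
We have $|V|\,m_L'(p)\geq p^{-1}\sum_{y\in V}\E\beta_y$.
\end{lemma}

\begin{proof}
Let $u=U_V[0]$, with configuration $\xi$. Change each mark to zero independently with probability $\varepsilon$. The new marks have parameter $(1-\varepsilon)p$. For an occupied site $y$, consider the event that $\sigma(y,u(y))$ is changed and that no other mark $\sigma(x,u(x))$ with $\xi(x)=1$ is changed. These events are disjoint. Given the original instructions, each has probability at least $\varepsilon(1-\varepsilon)^{|V|}$.

The number of particles that leave $V$ is nondecreasing in the odometer. By Lemma~\ref{lem:comparison}(a), the changes never lower it, and on the event attached to $y$ they raise it by at least the loss caused by kicking $y$. Hence
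\[
    |V|\bigl(m_L(p)-m_L((1-\varepsilon)p)\bigr)\geq\varepsilon(1-\varepsilon)^{|V|}\sum_{y\in V}\E\beta_y\,.
\]
Divide by $\varepsilon p$ and let $\varepsilon\downarrow0$.
\end{proof}

The next lemma relates the two losses. We write $P\alpha(y)$ for the average of $\alpha_z$ over the neighbors $z$ of $y$.

\begin{lemma}\label{lem:losses}
For every $y\in V$, we have $\alpha_y\geq P\alpha(y)$ on $\{\xi(y)=1\}$. Moreover,
\begin{align}
    \E\bigl[\alpha_y-P\alpha(y);\ \xi(y)=1\bigr]&\leq\E\beta_y\,,\label{eq:occupied}\\
    \E\bigl[\alpha_y;\ \xi(y)=0\bigr]&\leq p^{-1}\E\beta_y\,.\label{eq:empty}
\end{align}
\end{lemma}

\begin{proof}
Suppose that $\xi(y)=1$, and add a particle at $y$. One of the two particles jumps to a uniform neighbor $z$. The other is left with a fresh mark, so it sleeps with probability $p$ and must jump otherwise. Let $\alpha_{z,y}$ be the expected loss when a particle is added at $z$ and the particle at $y$ is kicked. Then
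\begin{equation}\label{eq:laplacian}
    \alpha_y-P\alpha(y)=\frac{1-p}{2d}\sum_{z\sim y}(\alpha_{z,y}-\alpha_z)\,.
\end{equation}

The order of the jumps does not matter, so we may compute $\alpha_{z,y}$ by postponing the kick. First stabilize after the addition at $z$. This has expected loss $\alpha_z$ and produces a configuration $\xi'$. If a jump has been made from $y$, then the changed mark is no longer current and nothing else happens. Otherwise $\xi'(y)=1$, and it remains to kick $y$ in $\xi'$. Therefore
\[
    0\leq\alpha_{z,y}-\alpha_z\leq\E[\beta_y(\xi')\mid\xi]\,.
\]
By Lemma~\ref{lem:stationary}, $\xi'$ has law $\pi_V$; if $z\notin V$, then $\xi'=\xi$. Together with \eqref{eq:laplacian}, this proves the first claim and \eqref{eq:occupied}.

Suppose next that $\xi(y)=0$. The added particle sleeps at once with probability $p$ and jumps otherwise. Hence $\alpha_y(\xi)=(1-p)\beta_y(\xi+\one_{\{y\}})$. Since $\pi_V$ is invariant under addition at $y$, we also have $\pi_V(\xi+\one_{\{y\}})\geq p\,\pi_V(\xi)$. Summing over $\xi$ proves \eqref{eq:empty}.
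\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slope}]
Let $F\coloneqq\{x\in Q_{L/2}:\xi(x)=1\}$, and let $\mathcal G$ be the event in Proposition~\ref{prop:vacant}.

\smallskip
\noindent\emph{Step 1.} We bound the exit time from $F$. On $\mathcal G$, every $x\in F$ has a vacant site in $Q_R(x)$. By the local central limit theorem, the walk from $x$ visits that site within $CR^2$ steps with probability at least $cR^{-d}$. With $\tau\coloneqq CR^{d+2}$, the Markov property gives
\[
    \max_x\mathbf E_x\tau_F\leq\tau\,,\qquad
    \max_{x\in Q_{L/4}}\mathbf P_x(X_{\tau_F}\notin Q_{L/2})\leq Ce^{-cL/\tau}\,.
\]
By symmetry of $G_F$, for $y\in F$ and $z\notin F$,
\[
    \sum_{x\in F}G_F(x,y)=\mathbf E_y\tau_F\leq\tau\,,\qquad
    \sum_{x\in F}\mathbf P_x(X_{\tau_F}=z)=\sum_{y\in F}P(y,z)\,\mathbf E_y\tau_F\leq\tau\,.
\]

\smallskip
\noindent\emph{Step 2.} We represent $\alpha$ by the stopped walk. For fixed $\xi$ and every $x$, optional stopping gives
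\[
    \alpha_x=\sum_{y\in F}G_F(x,y)\bigl(\alpha_y-P\alpha(y)\bigr)+\mathbf E_x\,\alpha_{X_{\tau_F}}\,.
\]
Sum over $x\in Q_{L/4}$. The exit point is either vacant or outside $Q_{L/2}$. On $\mathcal G$, the second possibility contributes at most one in total for large $L$. By Step~1 and the first claim of Lemma~\ref{lem:losses}, on $\mathcal G$,
\[
    \sum_{x\in Q_{L/4}}\alpha_x\leq
    \tau\sum_{y\in V:\,\xi(y)=1}\bigl(\alpha_y-P\alpha(y)\bigr)
    +(1+\tau)\sum_{y\in V:\,\xi(y)=0}\alpha_y+1\,.
\]
The right side is always nonnegative, and the left side is always at most $|V|(|V|+1)$. Take expectations, and use \eqref{eq:mean-one}, Lemma~\ref{lem:losses}, and $\P(\mathcal G^c)\leq L^{-3d}$. For large $L$,
\[
    |Q_{L/4}|\leq\frac{2(1+\tau)}p\sum_{y\in V}\E\beta_y+2\,.
\]
By Lemma~\ref{lem:russo}, $m_L'(p)\geq c/\tau\geq c(\log L)^{-300(d+2)}$. This proves the theorem.
\end{proof}

\begin{thebibliography}{99}

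\bibitem[Aizenman and Grimmett(1991)]{AG}
M.~Aizenman and G.~Grimmett.
\newblock Strict monotonicity for critical points in percolation and ferromagnetic models.
\newblock \emph{J. Stat. Phys.}, 63:817--835, 1991.

\bibitem[Armstrong and Smart(2014)]{AS}
S.~N. Armstrong and C.~K. Smart.
\newblock Quantitative stochastic homogenization of elliptic equations in nondivergence form.
\newblock \emph{Arch. Ration. Mech. Anal.}, 214:867--911, 2014.

\bibitem[Asselah et~al.(2024)]{AFG}
A.~Asselah, N.~Forien, and A.~Gaudilli\`ere.
\newblock The critical density for activated random walks is always less than 1.
\newblock \emph{Ann. Probab.}, 52, 2024.

\bibitem[Bou-Rabee and Panagiotis(2026)]{BP}
A.~Bou-Rabee and C.~Panagiotis.
\newblock Quantitative explosion and percolation of the divisible sandpile.
\newblock Preprint, 2026. arXiv:2609.02829.

\bibitem[Caffarelli and Souganidis(2010)]{CS}
L.~A. Caffarelli and P.~E. Souganidis.
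\newblock Rates of convergence for the homogenization of fully nonlinear uniformly elliptic pde in random media.
\newblock \emph{Invent. Math.}, 180:301--360, 2010.

\bibitem[Forien(2025)]{Forien}
N.~Forien.
\newblock A new proof of superadditivity and of the density conjecture for activated random walks on the line.
\newblock Preprint, 2025. arXiv:2502.02579.

\bibitem[Hoffman et~al.(2023)]{HRR}
C.~Hoffman, J.~Richey, and L.~T. Rolla.
\newblock Active phase for activated random walk on $\mathbb Z$.
\newblock \emph{Comm. Math. Phys.}, 399, 2023.

\bibitem[Hoffman et~al.(2024)]{HJJ}
C.~Hoffman, T.~Johnson, and M.~Junge.
\newblock The density conjecture for activated random walk.
\newblock Preprint, 2024. arXiv:2406.01731.

\bibitem[Johnson et~al.(2026)]{JJM}
T.~Johnson, M.~Junge, and J.~Meisel.
\newblock Stationary activated random walk: regularity, heavy tails, and remixing.
\newblock Preprint, 2026. arXiv:2609.31843.

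\bibitem[Lawler and Limic(2010)]{LawlerLimic}
G.~F. Lawler and V.~Limic.
\newblock \emph{Random Walk: A Modern Introduction}.
\newblock Cambridge University Press, 2010.

\bibitem[Levine and Liang(2024)]{LL}
L.~Levine and F.~Liang.
\newblock Exact sampling and fast mixing of activated random walk.
\newblock \emph{Electron. J. Probab.}, 29, 2024.

\bibitem[Levine and Silvestri(2024)]{LS}
L.~Levine and V.~Silvestri.
\newblock Universality conjectures for activated random walk.
\newblock \emph{Probab. Surv.}, 21, 2024. arXiv:2306.01698.

\bibitem[Rolla and Sidoravicius(2012)]{RS}
L.~T. Rolla and V.~Sidoravicius.
\newblock Absorbing-state phase transition for driven-dissipative stochastic dynamics on $\mathbb Z$.
\newblock \emph{Invent. Math.}, 188:127--150, 2012.

\bibitem[Rolla et~al.(2019)]{RSZ}
L.~T. Rolla, V.~Sidoravicius, and O.~Zindy.
\newblock Universality and sharpness in activated random walks.
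\newblock \emph{Ann. Henri Poincar\'e}, 20:1823--1835, 2019.

\bibitem[Stauffer and Taggi(2018)]{ST}
A.~Stauffer and L.~Taggi.
\newblock Critical density of activated random walks on transitive graphs.
\newblock \emph{Ann. Probab.}, 46:2190--2220, 2018.

\bibitem[Taggi(2019)]{TaggiActive}
L.~Taggi.
\newblock Active phase for activated random walks on $\mathbb Z^d$, $d\geq3$, with density less than one and arbitrary sleeping rate.
\newblock \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 55, 2019.

\bibitem[Taggi(2023)]{Taggi}
L.~Taggi.
\newblock Essential enhancements in Abelian networks: continuity and uniform strict monotonicity.
\newblock \emph{Ann. Probab.}, 51, 2023. arXiv:2003.00932.

\end{thebibliography}

\end{document}
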